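\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title[Albanese morphisms of klt pairs]
{Albanese morphisms of klt pairs with nef anti-canonical divisor
over fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\MO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

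\begin{document}

\begin{abstract}
Let $(X,\Delta)$ be a projective klt pair which admits a log resolution, over a
possibly imperfect field of characteristic $p>0$. If the field is separably closed
and $-(K_X+\Delta)$ is nef, we prove that the Albanese morphism is a flat fibration
which becomes Zariski locally trivial after an isogeny. Over any such field,
separably closed or not, we prove that $-(K_X+\Delta)$ is semi-ample whenever it is
numerically semi-ample. No assumption is made on $p$, on the dimension, or on
$F$-singularities. The case of regular varieties answers a question of Fan and Zhang.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Albanese morphism divides the study of a projective variety into that of an
abelian variety and that of the fibres. This works best when the fibres do not vary.
Demailly, Peternell and Schneider \cite{DPS96} conjectured that the Albanese morphism
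of a compact K\"ahler manifold with nef anti-canonical divisor is locally trivial.
Cao \cite{Cao19} proved this for projective manifolds, and Wang \cite{Wan22} extended
it to complex projective klt pairs. If $K_X+\Delta\equiv 0$, then $K_X+\Delta$ is
torsion and the Albanese morphism becomes a product after an isogeny
\cite{Kaw85}, \cite{Amb05}.

In positive characteristic, these problems were studied in \cite{PZ19}, \cite{EP23}
and \cite{Eji23}. The strongest result so far is due to Fan and Zhang
\cite[Theorems 1.1 and 1.2]{FZ26}. It treats strongly $F$-regular pairs over an
algebraically closed field whose Cartier index is prime to $p$. Two cases which occur
in the minimal model program are left open. First, klt singularities need not be
strongly $F$-regular, even for surfaces. Second, generic fibres of Mori fibre spaces
and of Iitaka fibrations are defined over imperfect fields. A regular variety over
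such a field may be geometrically non-reduced, and the known argument, which needs
all its self-products to be $F$-regular, does not apply. Fan and Zhang asked whether
local triviality and semi-ampleness nevertheless hold for regular varieties over
imperfect fields \cite[Question 3]{FZ26}.

We treat both cases at once.

\begin{thm}[cf. Theorem \ref{t-loc-triv}]\label{intro-loc-triv}
Let $k$ be a separably closed field of characteristic $p>0$. Let $(X,\Delta)$ be a
projective klt pair over $k$ which admits a log resolution. Assume that
$H^0(X,\MO_X)=k$ and that $-(K_X+\Delta)$ is nef. Then the Albanese morphism
$f:X\to A$ has the following properties.
\begin{enumerate}
\item $f$ is flat and $f_*\MO_X=\MO_A$.
\item There are an isogeny $\pi:A\to A$, an integer $l>0$ with $l\Delta$ integral,
and a Zariski open cover $A=\bigcup U_i$ with $U_i$-isomorphisms
\[
(X,l\Delta)\times_{A,\pi}U_i\simeq (X_0,(l\Delta)_0)\times_k U_i.
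\]
Here $l\Delta$ is regarded as a closed subscheme of $X$, and the subscript $0$
denotes the fibre over the origin.
\end{enumerate}
\end{thm}

\begin{thm}[cf. Theorem \ref{t-semiample}]\label{intro-semiample}
Let $k$ be any field of characteristic $p>0$. Let $(X,\Delta)$ be a projective klt
pair over $k$ which admits a log resolution. Assume that $-(K_X+\Delta)\equiv D$ for
a semi-ample $\Q$-Cartier $\Q$-divisor $D$.
\begin{enumerate}
\item We have $-(K_X+\Delta)\sim_{\Q}D$. In particular, $K_X+\Delta\equiv0$ implies
$K_X+\Delta\sim_{\Q}0$.
\item If $k$ is separably closed and $H^0(X,\MO_X)=k$, then
Theorem \ref{intro-loc-triv}(2) holds with the single open set $U_1=A$.
\end{enumerate}
\end{thm}

Both theorems also hold for strongly $F$-regular pairs over $F$-finite fields, with
arbitrary Cartier index and without a log resolution. We do not treat klt pairs for
which neither hypothesis is available.

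\subsection{Applications}

A regular variety is its own log resolution. Log resolutions also exist in dimension
at most three \cite{CP19}, \cite{KW21}. Hence we obtain the following unconditional
statement.

\begin{cor}\label{intro-cor}
The conclusions of Theorems \ref{intro-loc-triv} and \ref{intro-semiample} hold
\begin{enumerate}
\item for regular projective varieties of any dimension, with $\Delta=0$, and
\item for all projective klt pairs of dimension at most three.
\end{enumerate}
\end{cor}

Part (1) answers both parts of \cite[Question 3]{FZ26}. For surfaces over imperfect
fields with $K_X\equiv 0$, the torsion of $K_X$ is due to Tanaka \cite{Tan20};
see \cite{CWZ26} for effective results. Applying part (1) to a generic fibre gives a
consequence for smooth varieties.

\begin{cor}
Let $V\to T$ be a projective surjective morphism of varieties over a field of
characteristic $p>0$, with $V$ smooth. If $K_V$ is numerically trivial on the generic
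fibre, then $K_V\sim_{\Q}0$ over a dense open subset of $T$.
\end{cor}

\subsection{Outline of the proof}

Following \cite{FZ26}, we consider the projection $X\times\widehat A\to\widehat A$,
polarised by an ample divisor on $X$ twisted by the Poincar\'e bundle. It suffices to
show that its general polarised fibres are isomorphic. The passage from this to
homogeneous direct images and to local triviality (Section \ref{s-alb}) is adapted
from \cite{FZ26}, which builds on \cite{PZ19} and \cite{Eji23}.

In those papers, isotriviality comes from numerical flatness of direct images. We
prove only slope semistability (Theorem \ref{t-ss}), for which no self-product needs
to be $F$-regular. By Rosenlicht's theorem, this already gives isotriviality
(Theorem \ref{t-isotriv}). To handle klt singularities, we regard the
Harder--Narasimhan filtrations as a filtration of the section ring of the generic
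fibre, and test it by Frobenius traces on a resolution (Proposition \ref{p-rigid}).
Perturbing the boundary by a small multiple of a destabilising section is a classical
device of Viehweg. The same proposition, applied to a filtration by weights in
$\Pic^0$, gives Theorem \ref{intro-semiample}. Counting such weights under the trace
map is an idea of \cite{Eji23} and \cite{FZ26}.

\section{Preliminaries}

This section fixes our conventions, introduces the class of pairs we work with, and
collects some facts on sheaves on abelian varieties.

\subsection{Notation}

\begin{enumerate}
\item All fields have characteristic $p>0$. We write $F$ for the absolute Frobenius
morphism, and $q$ always stands for $p^e$. A field $k$ is \emph{$F$-finite} if
$[k:k^p]<\infty$. A bar denotes base change to an algebraic closure $\overline k$.
\item A \emph{variety} is an integral separated scheme of finite type over a field.
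It need not be geometrically reduced. A \emph{pair} $(X,\Delta)$ is a normal variety
with an effective $\Q$-divisor such that $K_X+\Delta$ is $\Q$-Cartier. A
\emph{log resolution} is a projective birational morphism from a regular variety on
which the exceptional locus and the strict transform of $\Delta$ form a simple normal
crossing divisor.
\item Divisors are actual divisors, not classes. Thus $H^0(X,G):=H^0(X,\MO_X(G))$ is
a subspace of the function field $K(X)$. The product of two subspaces of $K(X)$ is
the span of the products of their elements. For a birational morphism $\rho:Z\to X$,
we choose $K_Z$ with $\rho_*K_Z=K_X$.
\item A property holds for \emph{sufficiently ample} Cartier divisors $G$ if there is
an ample divisor $H$ such that it holds whenever $G-H$ is nef. Fujita's vanishing
theorem \cite[Theorem 1.5]{Kee03} says that, for a coherent sheaf $\mathcal F$ on a
projective scheme over a field, $\mathcal F(G)$ has no higher cohomology for
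sufficiently ample $G$.
\item Let $X$ be a normal variety over an $F$-finite field. The trace map
$F_*\MO_X(K_X)\to\MO_X(K_X)$ extends to an additive map $\Tr:K(X)\to K(X)$ with
$\Tr(x^py)=x\Tr(y)$. For every Weil divisor $G$, the iterate $\Tr^e$ identifies
$F^e_*\MO_X((1-q)K_X-G)$ with $\sHom(F^e_*\MO_X(G),\MO_X)$. We use the same map $\Tr$
on normal birational models of $X$, and on generic fibres of morphisms from $X$.
\end{enumerate}

\subsection{Birationally $F$-regular pairs}

Let $Z$ be a normal variety over an $F$-finite field and let $\Gamma$ be an effective
$\Q$-divisor on $Z$. Recall that $(Z,\Gamma)$ is \emph{strongly $F$-regular}
\cite{HW02} if, for each effective Weil divisor $D$, there is $e>0$ such that
\[
\Tr^e:F^e_*\MO_Z((1-q)K_Z-\lceil(q-1)\Gamma\rceil-D)\to\MO_Z
\]
is surjective.

\begin{dfn}
A pair $(X,\Delta)$ over an $F$-finite field is \emph{birationally $F$-regular} if
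there are a projective birational morphism $\rho:Z\to X$ and a strongly $F$-regular
$(Z,\Gamma)$ such that
\[
K_Z+\Gamma\geq\rho^*(K_X+\Delta).
\]
\end{dfn}

\begin{rem}\label{r-bfr}
Strongly $F$-regular pairs are birationally $F$-regular. So is a klt pair with a log
resolution $\rho:Z\to X$. Indeed, let $\Gamma$ be the positive part of
$\rho^*(K_X+\Delta)-K_Z$. It has simple normal crossing support and coefficients less
than one, so $(Z,\Gamma)$ is strongly $F$-regular.

Strong $F$-regularity is preserved by localisation, by smooth pullback and by
separable algebraic extension of the base field. Hence the same is true of birational
$F$-regularity.
\end{rem}

\subsection{Sheaves on abelian varieties}

Let $S$ be an abelian variety of positive dimension over an $F$-finite field $k$.
Degrees, slopes and semistability refer to a fixed polarisation of $S$. We write
$\Pic^0$ additively.

\begin{lem}\label{l-slope}
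Let $E$ and $E'$ be nonzero torsion-free sheaves on $S$.
\begin{enumerate}
\item If $E$ and $E'$ are semistable, then so is $E\otimes E'$ modulo torsion. In
general, every nonzero torsion-free quotient of $E\otimes E'$ has
$\mu_{\min}\geq\mu_{\min}(E)+\mu_{\min}(E')$.
\item We have $\Hom(F^e_*E,E')\simeq\Hom(E,F^{e*}E')$. Every nonzero torsion-free
quotient of $F^e_*E$ has $\mu_{\min}\geq\mu_{\min}(E)/q$.
\end{enumerate}
\end{lem}

\begin{proof}
Harder--Narasimhan filtrations commute with field extensions
\cite[Theorem 1.3.7]{HL10}. As $\Omega^1_{\overline S}$ is trivial, Frobenius
pullbacks of semistable sheaves are semistable \cite{MR83}. So (1) follows from
\cite{RR84}; see also \cite[Theorem 6.1]{Lan04}. The isomorphism in (2) is duality for
the finite flat morphism $F^e$, since $\omega_S\simeq\MO_S$. For a semistable quotient
$E'$ of $F^e_*E$, it gives a nonzero map from $E$ to the semistable sheaf $F^{e*}E'$.
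Hence $q\mu(E')\geq\mu_{\min}(E)$.
\end{proof}

A coherent sheaf $E$ on $S$ is \emph{homogeneous} if
$t_a^*\overline E\simeq\overline E$ for all translations $t_a$ with
$a\in S(\overline k)$. Such a sheaf is locally free. We say that $E$ is
\emph{of weight} $Q\in\Pic^0(\overline S)$ if $\overline E$ is an iterated extension
of copies of $Q$. Weights add under tensor products and are multiplied by $q$ under
$F^{e*}$. There is no nonzero map between sheaves of different weights.

\begin{lem}\label{l-homog}
Assume that $k$ is separably closed. Let $E$ be a homogeneous sheaf on $S$.
\begin{enumerate}
\item There is a decomposition $E=\bigoplus_Q E^Q$ with $E^Q$ of weight $Q$. In
particular, $E$ is semistable of degree zero.
\item If $m>0$ is sufficiently divisible, then each $[m]^*E^Q$ is a direct sum of
copies of $mQ$, and these line bundles generate a free subgroup of $\Pic^0(S)$.
\item Let $P_i\in\Pic^0(S)$ be finitely many distinct line bundles and let $V_i$ be
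finite-dimensional $k$-vector spaces. Every reflexive subsheaf of
$\bigoplus V_i\otimes_k P_i$ of non-negative degree equals
$\bigoplus V_i'\otimes_kP_i$ for some subspaces $V'_i\subset V_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Over $\overline k$, assertion (1) is \cite[Theorem 4.17]{Muk78}. The projectors are
idempotents in the centre of $\operatorname{End}(E)\otimes_k\overline k$. They are
defined over $k$ because $\overline k/k$ is purely inseparable.

Since $[p]^*$ kills $H^1(\overline S,\MO_{\overline S})$, the sheaf $[m]^*E^Q$ is a
direct sum of copies of $mQ$ over $\overline k$ for sufficiently divisible $m$. Since
$[p]$ factors through the relative Frobenius morphism of the dual abelian variety, we
may also assume that $mQ$ is defined over $k$. The evaluation map
$\Hom(mQ,[m]^*E^Q)\otimes_k mQ\to[m]^*E^Q$ is then an isomorphism. A further multiple
of $m$ kills the torsion of the group generated by the weights. This proves (2).

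A subsheaf as in (3) projects injectively to a partial direct sum of the same rank.
By degrees, this projection is an isomorphism in codimension one, hence an
isomorphism. Now (3) follows, as $\Hom(P_i,P_j)$ is $k$ for $i=j$ and zero otherwise.
\end{proof}

\section{Filtrations compatible with the trace map}\label{s-filt}

The goal of this section is Proposition \ref{p-rigid}. It says that a filtration of a
section ring which is compatible with the trace map is trivial on a nonzero ideal.
We work in the following setting.

\begin{nota}\label{n-filt}
Let $(Y,\Delta)$ be a projective birationally $F$-regular pair over an $F$-finite
field $\kappa$ such that $N:=-(K_Y+\Delta)$ is nef. Fix $\rho:Z\to Y$ and $\Gamma$ as
in the definition. Let $L$ be an ample Cartier divisor on $Y$. We also write $L$ for
$\rho^*L$, and $H^0(G)$ for $H^0(Z,G)$. Set
\[
R_n:=H^0(Y,nL),\quad V_{d,q}:=H^0(Y,dL+\lfloor(q-1)N\rfloor),\quad
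M_q:=\lfloor(q-1)\rho^*N\rfloor.
\]
Since $\lfloor(q-1)N\rfloor\leq(1-q)K_Y$, we have $\Tr^e(V_{d,q}R_{qn-d})\subset R_n$.

If $G$ is a Cartier divisor on $Z$ with $G\leq dL$, then $H^0(G)\subset R_d$ and
$H^0(G+M_q)\subset V_{d,q}$. Any Cartier divisor $G$ is linearly equivalent to such a
divisor for $d\gg0$. Indeed, $\rho_*\MO_Z(dL-G)$ is then globally generated, and
$G-\dv(u)\leq dL$ for each nonzero section $u$.
\end{nota}

\subsection{Generation of sections}

\begin{lem}\label{l-mult}
If $G_1$ and $G_2$ are sufficiently ample Cartier divisors on $Z$, then for all
$e\geq0$,
\[
H^0(G_1)\,H^0(G_2+M_q)=H^0(G_1+G_2+M_q).
\]
\end{lem}

\begin{proof}
Each $\MO_Z(M_q)$ is the tensor product of a nef line bundle with one of finitely many
sheaves $\mathcal F$. Apply Fujita vanishing on $Z\times_\kappa Z$ to the kernel of
the restriction map from $\MO_Z\boxtimes\mathcal F$ to the diagonal, and use the
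K\"unneth formula.
\end{proof}

\begin{lem}\label{l-trace}
Let $D$ be an effective Weil divisor on $Z$. There is a power $q_0>1$ of $p$ such
that, for all sufficiently ample $G$ and all powers $q$ of $q_0$,
\[
H^0(G)\subset\Tr^e\bigl(H^0(qG+M_q-c_qD)\bigr),\qquad c_q:=\frac{q-1}{q_0-1}.
\]
The required ampleness depends on $D$ but not on $q$.
\end{lem}

\begin{proof}
Choose $q_0=p^{e_0}>1$ such that $\Tr^{e_0}:F^{e_0}_*\MO_Z(\Theta)\to\MO_Z$ is
surjective, where
\[
\Theta:=(1-q_0)K_Z-\lceil(q_0-1)\Gamma\rceil-D.
\]
Choose an ample Cartier divisor $H_0$ such that $\MO_Z(\Theta+H_0)$ is generated by
global sections $v_1,\dots,v_r$. These give a surjection
$F^{e_0}_*\MO_Z(-H_0)^{\oplus r}\to\MO_Z$. By Fujita vanishing for its kernel, there
is an ample divisor $H_1$ with $H_1-H_0$ nef such that
\begin{equation}\label{e-one-step}
H^0(G)=\sum_j\Tr^{e_0}\bigl(v_jH^0(q_0G-H_0)\bigr)
\end{equation}
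whenever $G-H_1$ is nef. In that case $q_0G-H_0-H_1$ is nef as well.

We claim that $H^0(G)\subset\Tr^e(H^0(qG+c_q\Theta))$ for all such $G$ and all powers
$q$ of $q_0$. This is clear for $q=1$. Assume it for $q$, and apply it to $q_0G-H_0$
in \eqref{e-one-step}. Since $v_j\Tr^e(w)=\Tr^e(v_j^qw)$ and $c_{qq_0}=c_q+q$, we
obtain the claim for $qq_0$.

Finally, $\Theta\leq(q_0-1)\rho^*N-D$, and therefore $c_q\Theta\leq M_q-c_qD$.
\end{proof}

\subsection{Compatible filtrations}

\begin{dfn}\label{d-compat}
A \emph{filtration} $\nu$ consists of functions $\nu_n:R_n\to\R\cup\{\infty\}$ for
$n\geq1$ such that $\nu_n^{-1}(\infty)=\{0\}$, each set $\{\nu_n\geq t\}$ is a
$\kappa$-subspace, and $\nu_{m+n}(xy)\geq\nu_m(x)+\nu_n(y)$. Each $\nu_n$ takes only
finitely many values.

For $\gamma\in\R$, we say that $\nu$ is \emph{$\gamma$-compatible} if for each
$d\gg0$ there is a constant $C_d$ such that
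\[
q\,\nu_n(\Tr^e(vx))\geq\nu_{qn-d}(x)+q\gamma-C_d
\]
whenever $qn>d$, $v\in V_{d,q}$ and $x\in R_{qn-d}$.
\end{dfn}

\begin{prop}\label{p-rigid}
Let $\nu$ be a $\gamma$-compatible filtration with $\gamma\geq0$. Set
\[
b:=\sup\{\nu_m(s)/m\mid m\geq1,\ 0\neq s\in R_m\}.
\]
\begin{enumerate}
\item We have $\gamma=0$ and $b<\infty$.
\item There is $d_0$ with the following property. If $G$ is sufficiently ample,
$d\geq d_0$ and $G\leq dL$, then $\nu_d(x)=db$ for every nonzero $x\in H^0(G)$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $d_0>0$ such that $C_d$ exists for all $d\geq d_0$. Let $d\geq d_0$. Let
$G\leq dL$ be globally generated and sufficiently ample for Lemma \ref{l-mult} and for
Lemma \ref{l-trace} with $D=0$. Let $t_n$ be the minimum of $\nu_{nd}$ on $H^0(nG)$.
Lemma \ref{l-mult} with $e=0$ gives $t_{m+n}\geq t_m+t_n$. Hence
\[
t:=\lim t_n/n=\sup t_n/n
\]
exists in $\R\cup\{\infty\}$.

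By Lemmas \ref{l-trace} and \ref{l-mult}, for infinitely many $q$ we have
\[
H^0(G)\subset\Tr^e\bigl(V_{d,q}\,H^0((q-1)G)\bigr).
\]
Thus $qt_1\geq t_{q-1}+q\gamma-C_d$. Dividing by $q$ and passing to the limit, we get
$t_1\geq t+\gamma$. As $t\geq t_1$ and $\gamma\geq 0$, it follows that $\gamma=0$, that
$t$ is finite, and that $t_n=nt$ for all $n$.

Now take $m\geq 1$ and a nonzero $s\in R_{md}$. Apply Lemma \ref{l-trace} to
$D:=\dv(s)+mdL$ and to $nG$, for a fixed large $n>m$. For large powers $q$ of the
resulting $q_0$, the inequality $G\leq dL$ and Lemma \ref{l-mult} give
\begin{align*}
H^0(qnG+M_q-c_qD)&\subset s^{c_q}H^0((qn-c_qm)G+M_q)\\
&\subset V_{d,q}\,s^{c_q}H^0((qn-c_qm-1)G).
\end{align*}
Therefore
\[
qnt\geq c_q\,\nu_{md}(s)+(qn-c_qm-1)t-C_d.
\]
Since $c_q\to\infty$, we obtain $\nu_{md}(s)\leq mt$. For a nonzero $s\in R_m$, this
yields $d\,\nu_m(s)\leq\nu_{md}(s^d)\leq mt$. So $db\leq t=t_1$. The opposite
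inequality $\nu_d(x)\leq db$ for $x\neq 0$ holds by the definition of $b$.
\end{proof}

\section{Direct images on abelian varieties}

We first prove that direct images of a polarisation are semistable with proportional
slopes (Subsection \ref{ss-ss}). We then deduce isotriviality
(Subsection \ref{ss-isotriv}).

\begin{nota}\label{n-direct}
Let $(W,\Delta)$ be a projective birationally $F$-regular pair over an $F$-finite
field $k$ such that $N:=-(K_W+\Delta)$ is nef. Let $g:W\to S$ be a surjective morphism
to an abelian variety of positive dimension. Let $L$ be a $g$-very ample Cartier
divisor, and set $E_n:=g_*\MO_W(nL)$.

We apply Notation \ref{n-filt} to the generic fibre $Y$ of $g$, with $\kappa=K(S)$.
Thus $R_n$ is the generic stalk of $E_n$.
\end{nota}

\subsection{Semistability}\label{ss-ss}

\begin{lem}\label{l-gg}
For each $d\gg0$ there is a divisor $H_d$ on $S$ such that
$g_*\MO_W(dL+\lfloor jN\rfloor)\otimes\MO_S(H_d)$ is globally generated for all
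$j\geq0$.
\end{lem}

\begin{proof}
Choose a very ample divisor $H$ on $S$ such that $L+g^*H$ is ample. Set
$\mathcal G_j:=\MO_W(d(L+g^*H)+\lfloor jN\rfloor)$. For $d\gg0$, Fujita vanishing shows
that $\mathcal G_j(ag^*H)$ has no higher cohomology for all $j,a\geq0$. Taking
$a\gg0$, we get $R^ig_*\mathcal G_j=0$ for $i>0$. Hence $(g_*\mathcal G_j)(aH)$ has no
higher cohomology for $a\geq0$. By Castelnuovo--Mumford regularity, we can take
$H_d:=(d+\dim S)H$.
\end{proof}

\begin{thm}\label{t-ss}
In Notation \ref{n-direct}, assume that the fibres of $g$ over all points of
codimension one are irreducible. Then there is $b\in\R$ such that $E_m$ is semistable
of slope $mb$ for every $m\geq1$.
\end{thm}

\begin{proof}
We divide the argument into three steps.

\medskip\noindent
\textbf{Step 1.} \emph{The Harder--Narasimhan filtrations define a $0$-compatible
filtration.}

For $0\neq x\in R_n$, let $\nu_n(x)$ be the maximum of $\mu_{\min}(\mathcal G)$ over
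the subsheaves $\mathcal G\subset E_n$ whose generic stalk contains $x$. The subspaces
$\{\nu_n\geq t\}$ are the generic stalks of the terms of the Harder--Narasimhan
filtration of $E_n$. By Lemma \ref{l-slope}(1), $\nu$ is a filtration.

Let $d\gg0$. By Lemma \ref{l-gg}, the $\kappa$-vector space $V_{d,q}$ is spanned by
elements $v\in H^0(W,dL+\lfloor(q-1)N\rfloor+g^*H_d)$. Each such $v$ defines an
$\MO_S$-linear map
\[
F^e_*\bigl(E_{qn-d}(-H_d)\bigr)\to E_n,\qquad x\mapsto\Tr^e(vx).
\]
Lemma \ref{l-slope}(2) now gives the following statement.
\begin{enumerate}
\item[$(*)$] Let $\mathcal G\subset E_{qn-d}$ be a nonzero subsheaf with generic stalk
$U$. Then $\Tr^e(V_{d,q}U)$ is zero or is the generic stalk of a subsheaf of $E_n$ with
$\mu_{\min}\geq(\mu_{\min}(\mathcal G)-\deg H_d)/q$.
\end{enumerate}
In particular, $\nu$ is $0$-compatible.

Let $b$ and $d_0$ be as in Proposition \ref{p-rigid}, with $d_0$ large enough for
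$(*)$. Then $\mu_{\max}(E_n)\leq nb$ for all $n$. Set $T_n:=\{\nu_n\geq nb\}$, and let
$\mathcal T_n\subset E_n$ be the saturated subsheaf with generic stalk $T_n$. It is
zero or semistable of slope $nb$, and $T_mT_n\subset T_{m+n}$. From now on, we fix
$m\geq1$.

\medskip\noindent
\textbf{Step 2.} \emph{There are $n\geq 1$ and a semistable subsheaf
$\mathcal J\subset E_n$ of slope $nb$ whose generic stalk $J$ satisfies:}
\begin{enumerate}
\item[(a)] \emph{the subsystem of $|nL|$ on $Y$ defined by $J$ has no fixed component;}
\item[(b)] $JR_m\subset T_{n+m}$.
\end{enumerate}

Fix a sufficiently ample $G\leq dL$ with $d\geq d_0$, and a nonzero $y\in H^0(G)$.
Proposition \ref{p-rigid}(2), applied to $G+jL$, gives
\begin{equation}\label{e-conductor}
yR_j\subset T_{d+j}\qquad(j\geq1).
\end{equation}
The divisor $D:=\dv(y)+2dL-G$ on $Z$ is effective. Let $G'$ be globally generated and
sufficiently ample for Lemma \ref{l-trace} with this $D$. Choose $n\geq 1$ such that
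$\rho_*\MO_Z(nL-G')$ is generated by nonzero sections $u_1,\dots,u_r$, and set
$G_i:=G'-\dv(u_i)\leq nL$. As $\rho$ is an isomorphism over the codimension one points
of $Y$, the subspace $\sum_iH^0(G_i)=\sum_iu_iH^0(G')$ of $R_n$ has no fixed component
on $Y$.

Let $q$ be a large power of the number $q_0$ attached to $D$. Then $qG_i-2dL$ is
sufficiently ample and is at most $(qn-2d)L$. By Lemma \ref{l-mult} and
Proposition \ref{p-rigid}(2),
\[
H^0(qG_i+M_q-D)=y\,H^0(qG_i-2dL)\,H^0(G+M_q)\subset V_{d,q}\,y\,T_{qn-2d}.
\]
Set $J:=\Tr^e(V_{d,q}\,y\,T_{qn-2d})\subset R_n$. Since $c_q\geq1$,
Lemma \ref{l-trace} shows that $J$ contains every $H^0(G_i)$. This proves (a).

Below, $C$ denotes a constant independent of $q$. The line $\kappa y$ is the generic
stalk of a fixed rank one subsheaf of $E_d$. So, by Lemma \ref{l-slope}(1) and $(*)$,
the space $J$ is the generic stalk of a subsheaf $\mathcal J\subset E_n$ with
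$\mu_{\min}(\mathcal J)\geq nb-C/q$. Slopes of sheaves of bounded rank form a discrete
set. Hence $\mu_{\min}(\mathcal J)\geq nb$ for large $q$. Together with
$\mu_{\max}(E_n)\leq nb$, this shows that $\mathcal J$ is semistable of slope $nb$.

For $x\in R_m$, the inclusion \eqref{e-conductor} gives
\[
xJ=\Tr^e(V_{d,q}\,x^qy\,T_{qn-2d})\subset\Tr^e(V_{d,q}\,T_{q(n+m)-d}).
\]
Thus $\nu_{n+m}\geq(n+m)b-C/q$ on $JR_m$. As $\nu_{n+m}$ takes finitely many values,
(b) holds for large $q$.

\medskip\noindent
\textbf{Step 3.} \emph{$E_m$ is semistable of slope $mb$.}

Let $\mathcal K$ be the kernel of the map
\[
\sHom(\mathcal J,\mathcal T_{n+m})\to
\sHom(\mathcal J\otimes\mathcal J,\mathcal T_{2n+m})
\]
which sends $\varphi$ to $z\otimes z'\mapsto\varphi(z)z'-\varphi(z')z$. By
Lemma \ref{l-slope}(1), both sheaves are semistable of slope $mb$. By (b),
multiplication gives an injection $E_m\to\mathcal K$. So $\mathcal K$ is nonzero and
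semistable of slope $mb$. It remains to prove that $E_m\to\mathcal K$ is surjective at
each point $s\in S$ of codimension one.

Set $W':=W\times_S\Spec\MO_{S,s}$. We claim that $\mathcal J_s$ generates
$\MO_{W'}(nL)$ at the generic point of every prime divisor $\Pi$ on $W'$. If $\Pi$
meets $Y$, this is (a). Otherwise $\Pi$ is the support of the closed fibre, which is
irreducible. Suppose that all elements of $\mathcal J_s$ vanish along $\Pi$. For large
$j$, every product of $j$ such elements is then divisible in $(E_{jn})_s$ by a
uniformiser of $\MO_{S,s}$. So the image of $\mathcal J^{\otimes j}$ in $E_{jn}$ is not
saturated at $s$. This image has slope at least $jnb$, and hence its saturation has
slope greater than $jnb$. This contradicts $\mu_{\max}(E_{jn})\leq jnb$ and proves the
claim.

An element of $\mathcal K_s$ is multiplication by some $x\in K(W)$ with
$x\mathcal J_s\subset(E_{n+m})_s$. By the claim, $x$ is a section of $\MO_{W'}(mL)$ in
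codimension one. Since $W'$ is normal, we have $x\in(E_m)_s$.
\end{proof}

\subsection{Isotriviality}\label{ss-isotriv}

\begin{thm}\label{t-isotriv}
In the situation of Theorem \ref{t-ss}, assume moreover that $g$ is flat. After
replacing $L$ by a positive multiple, there are a variety $T$ over $\overline k$, a
dominant morphism $T\to\overline S$, a polarised $\overline k$-scheme $(W_0,L_0)$, and
a $T$-isomorphism $W\times_ST\simeq W_0\times T$ under which $L$ and $L_0$ are
isomorphic on each closed fibre.
\end{thm}

\begin{proof}
Taking a multiple of $L$, we may assume that all $E_n$ with $n\geq 1$ are locally free
and that $\Sym^nE_1\to E_n$ is surjective. Replacing $L$ by
$(\operatorname{rank}E_1)L-g^*\det E_1$, we may also assume that $b=0$ in
Theorem \ref{t-ss}. Choose $m$ such that the kernel of $\Sym^mE_1\to E_m$ cuts out the
subscheme $W$ of $\mathbb P(E_1)$. The rest of the proof uses only these vector
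bundles, and we work over $\overline k$.

Let $V$ be a vector space of dimension $\operatorname{rank}E_1$. Let
$\beta:\mathcal B\to\overline S$ be the frame bundle of $E_1$, which is a torsor under
$\mathrm{GL}(V)$. The surjection $\Sym^mV\otimes\MO_{\mathcal B}\to\beta^*E_m$ defines
an equivariant morphism $\psi$ from $\mathcal B$ to a Grassmannian. Let $\Xi$ be the
closure of its image, and let $\bigoplus_j\Sigma_j$ be the homogeneous coordinate ring
of $\Xi$ in the Pl\"ucker embedding.

We claim that every nonzero invariant rational function $\theta$ on $\Xi$ is constant.
For some $j>0$, the subrepresentation
\[
M:=\{v\in\Sigma_j\mid\theta v\in\Sigma_j\}
\]
is nonzero. It is a subquotient of a tensor power of $V$. Consider the vector bundles
associated with $\mathcal B$ and representations of $\mathrm{GL}(V)$. They all have
degree zero, because their determinants are powers of $\det E_1$. Tensor powers of
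$E_1$ are semistable by Lemma \ref{l-slope}(1). Hence the bundle $\mathcal M$
associated with $M$ is semistable of degree zero.

The equivariant maps $v\mapsto\psi^*v$ and $v\mapsto\psi^*(\theta v)$ descend to
nonzero homomorphisms
\[
\alpha,\alpha':\mathcal M\to(\det E_m)^{\otimes j}.
\]
They satisfy $\alpha'=\theta_S\alpha$, where $\theta_S$ is the rational function on
$\overline S$ with $\beta^*\theta_S=\psi^*\theta$. Their images have non-negative
degree, and the target has degree zero. So $\alpha$ and $\alpha'$ are surjective in
codimension one. It follows that $\theta_S$ has neither zeros nor poles, which proves
the claim.

By Rosenlicht's theorem \cite{Ros56}, invariant rational functions separate general
orbits. Thus $\Xi$ has a dense open orbit. Take a closed point $\xi$ of this orbit.
Then $\psi^{-1}(\xi)$ dominates $\overline S$. Let $T$ be a dominant irreducible
component, with its reduced structure. Over $T$, the bundle $E_1$ is trivialised and
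the kernel of $\Sym^mV\otimes\MO_T\to E_m|_T$ is constant. Hence
$W\times_ST\subset\mathbb P(V)\times T$ is a product.
\end{proof}

\section{Albanese morphisms}\label{s-alb}

We now lift the translations of the Albanese variety to $X$
(Subsection \ref{ss-homog}) and deduce local triviality (Subsection \ref{ss-loc}).

\begin{nota}\label{n-alb}
Let $k$ be a separably closed $F$-finite field. Let $(X,\Delta)$ be a projective
birationally $F$-regular pair over $k$ such that $H^0(X,\MO_X)=k$ and
$N:=-(K_X+\Delta)$ is nef.

A morphism $f:X\to A$ to an abelian variety is \emph{generating} if the set
$f(\overline X)$ lies in no translate of a proper abelian subvariety of $\overline A$.
The Albanese morphism $f:X\to A$ exists and commutes with field extensions, and
$f^*:\widehat A\to\Pic_{X/k}$ is a closed immersion \cite{LS24}. It is generating:
otherwise its composite with a nonzero quotient of $\overline A$ would be constant,
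and $f^*$ would kill the dual of this quotient. The case $A=0$ is trivial in what
follows, and we ignore it.
\end{nota}

\subsection{Homogeneity}\label{ss-homog}

\begin{thm}\label{t-homog}
In Notation \ref{n-alb}, let $f:X\to A$ be a generating morphism. Then $f$ is flat and
surjective. Moreover, there is an $f$-very ample Cartier divisor $L$ with the following
properties.
\begin{enumerate}
\item The sheaf $f_*\MO_X(nL+jK_X)$ is homogeneous for all $n,j\in\Z$.
\item For $E_n:=f_*\MO_X(nL)$, the map $\Sym^nE_1\to E_n$ is surjective for all
$n\geq1$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $B$ be a very ample line bundle on $X$, and let $\mathcal P$ be the Poincar\'e
bundle on $A\times\widehat A$. Consider
\[
g:X\times_k\widehat A\to\widehat A
\quad\text{and}\quad
\mathrm{pr}_1^*B\otimes(f\times\mathrm{id})^*\mathcal P.
\]
The morphism $g$ is flat with irreducible fibres, and this line bundle is $g$-ample.
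The pair $(X\times_k\widehat A,\mathrm{pr}_1^*\Delta)$ is birationally $F$-regular by
Remark \ref{r-bfr}, and its anti-log canonical divisor is nef. So
Theorem \ref{t-isotriv} applies to some power, say the $c$-th, of this line bundle.

Replace $B$ by $B^{\otimes c}$, and fix $t_0\in T(\overline k)$. Composing
$T\to\widehat A_{\overline k}$ with $[c]$, we obtain a dominant morphism
$t\mapsto P_t$ from $T$ to $\widehat A_{\overline k}$. We also obtain an algebraic
family of automorphisms $h_t$ of $\overline X$ with $h_{t_0}=\mathrm{id}$ and
\[
h_t^*(B\otimes f^*P_{t_0})\simeq B\otimes f^*P_t.
\]
Since $H^0(\overline X,\MO_{\overline X})=\overline k$, the rigidity lemma
\cite[Proposition 6.1]{MFK94} gives a morphism $a:T\to\overline A$ with
$f\circ h_t=t_{a(t)}\circ f$. As $P_{t_0}$ is translation invariant, we get
$h_t^*B\simeq B\otimes f^*(P_t-P_{t_0})$.

Let $\Phi\subset(A\times\widehat A)(\overline k)$ be the set of $(a,P)$ for which some
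automorphism $h$ of $\overline X$ satisfies
\[
f\circ h=t_a\circ f,\qquad h^*B\simeq B\otimes f^*P.
\]
This is a subgroup. It contains the irreducible constructible set
$\{(a(t),P_t-P_{t_0})\}$, which passes through the origin. Hence it contains the
abelian subvariety $\Phi_0$ generated by this set, and $\Phi_0$ surjects onto
$\widehat A_{\overline k}$. For $E:=f_*B$ and $(a,P)\in\Phi$, we have
\begin{equation}\label{e-semihom}
t_a^*\overline E\simeq\overline E\otimes P.
\end{equation}

Let $X'$ be the normalisation of $f(\overline X)_{\mathrm{red}}$, and let $r>0$ be the
rank of the pullback of $\overline E$ to $X'$. If $(0,P)\in\Phi$, taking determinants
in \eqref{e-semihom} shows that $rP$ is trivial on $X'$. Since $f$ is generating, the
map $\Pic^0(\overline A)\to\Pic(X')$ has finite kernel. So $\Phi_0\to\overline A$ has
finite kernel. It is surjective because $\dim\Phi_0\geq\dim A$. Therefore $f$ is
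surjective, and $E$ is locally free of rank $r$ by \eqref{e-semihom}.

Choose $L$ with $\MO_X(L)\simeq B^{\otimes r}\otimes f^*(\det E)^{-1}$. By
\eqref{e-semihom}, every $h$ as above preserves the class of $L$. It also preserves
the dualising sheaf of $\overline X$ up to isomorphism. Hence it preserves the pullback
of $\MO_X(jK_X)$, which is obtained from the dualising sheaf by tensor products and
duals. Since every translation lifts to such an $h$, property (1) holds. Replacing $L$
by a multiple, we get $f$-very ampleness and (2). Finally, $f$ is flat because all
$E_n$ are locally free.
\end{proof}

\subsection{Local triviality}\label{ss-loc}

\begin{thm}\label{t-loc-triv}
In Notation \ref{n-alb}, the Albanese morphism $f:X\to A$ satisfies (1) and (2) of
Theorem \ref{intro-loc-triv}. If, for $L$ as in Theorem \ref{t-homog}, any two weights
of $E_1$ differ by a torsion element, then one can take $U_1=A$.
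\end{thm}

\begin{proof}
Take $L$ and $E_n$ as in Theorem \ref{t-homog}. We already know that $f$ is flat.

\medskip\noindent
\textbf{Step 1.} \emph{We have $f_*\MO_X=\MO_A$.}

Write $E_0=f_*\MO_X=\bigoplus E_0^Q$ as in Lemma \ref{l-homog}(1). Suppose that $E_0^0$
has rank greater than one. As $h^0(E_0)=1$, the quotient $E^0_0/\MO_A$ is nonzero of
weight $0$, so it has a nonzero section. This section gives a nonzero element in the
kernel of $H^1(A,\MO_A)\to H^1(A,E_0)\subset H^1(X,\MO_X)$. This is impossible, as
$\widehat A\to\Pic_{X/k}$ is a closed immersion. Thus $E_0^0=\MO_A$.

The generic stalk of $E_0$ is a field graded by the weights, and its part of weight $0$
is $K(A)$. So each nonzero $E^Q_0$ is a line bundle in $\Pic^0(A)$. The nonzero map
$f^*E_0^Q\to\MO_X$ is an isomorphism, since its source is numerically trivial. This
forces $Q=0$.

\medskip\noindent
\textbf{Step 2.} \emph{The morphism $f$ is locally trivial after an isogeny.}

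By Lemma \ref{l-homog}(2), for a suitable $\pi=[m]$ we have
$\pi^*E_1=\bigoplus_{i=0}^rP_i$, where the $P_i$ generate a free subgroup
$\Lambda\subset\Pic^0(A)$. Fix line bundles representing a basis of $\Lambda$, and
represent each $w\in\Lambda$ by the corresponding tensor product $P_w$. Give the
variable $x_i$ degree $(1,P_i)\in\Z\times\Lambda$. Then
\[
\Sym(\pi^*E_1)=\bigoplus_{n,w}k[x_0,\dots,x_r]_{n,w}\otimes_kP_w.
\]
The kernel of $\Sym^n\pi^*E_1\to\pi^*E_n$ is locally free of degree zero. By
Lemma \ref{l-homog}(3), the homogeneous ideal of $X\times_{A,\pi}A$ is therefore
$\bigoplus I_{n,w}\otimes_kP_w$ for a graded ideal $I\subset k[x_0,\dots,x_r]$. Over
any open set $U$ on which the chosen basis of $\Lambda$ is trivial, we get
\[
X\times_{A,\pi}U\simeq\operatorname{Proj}(k[x_0,\dots,x_r]/I)\times_kU.
\]
Restricting to the origin identifies the first factor with $X_0$.

If the weights of $E_1$ differ by torsion elements, then all $P_i$ are equal. In that
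case $\mathbb P(\pi^*E_1)=\mathbb P^r\times_k A$, and the isomorphism is global.

\medskip\noindent
\textbf{Step 3.} \emph{These trivialisations preserve $l\Delta$ for some $l>0$.}

By Steps 1 and 2, all fibres of $f$ are geometrically irreducible. Take $l>0$ such that
$lN$ is Cartier, so that $l\Delta$ is integral. Apply Theorem \ref{t-ss} to $f$ and a
multiple of $L+lN$. There is $b$ such that $f_*\MO_X(nL+nlN)$ is semistable of slope
$nb$ for all sufficiently divisible $n$. For a fixed $d\gg0$ and $n>d$, this sheaf
receives a nonzero map from $E_{n-d}\otimes f_*\MO_X(dL+nlN)$. Lemmas \ref{l-gg} and
\ref{l-slope}(1) give $nb\geq-\deg H_d$. Hence $b\geq0$.

Fix such an $n$ for which $nL+nlN$ is $f$-very ample, and replace $l$ by $nl$. Set
$\mathcal I_j:=f_*\MO_X(jL-l\Delta)\subset E_j$. For $j\gg0$, the multiplication map
\[
f_*\MO_X(nL+lN)\otimes f_*\MO_X((j-n)L+lK_X)\to\mathcal I_j
\]
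is surjective. The second factor is homogeneous, so $\deg\mathcal I_j\geq0$. Moreover,
$\mathcal I_j$ is reflexive because $f$ is flat and $X$ is normal. Thus the inverse
image of $\pi^*\mathcal I_j$ in $\Sym^j\pi^*E_1$ is reflexive of non-negative degree.
By Lemma \ref{l-homog}(3), it has the form $\bigoplus_w I'_{j,w}\otimes_kP_w$. So the
subscheme $l\Delta$ is also constant in the trivialisations of Step 2.
\end{proof}

\section{Semi-ampleness}

We prove semi-ampleness in the setting of Notation \ref{n-alb}
(Theorem \ref{t-semiample}). We then pass to arbitrary base fields
(Subsection \ref{ss-fields}).

\subsection{Numerically trivial line bundles}

The following lemma relies on the Frobenius factorisation of \cite{Tan21}.

\begin{lem}\label{l-num-triv}
In Notation \ref{n-alb}, let $M$ be a numerically trivial line bundle on $X$. There are
a generating morphism $f:X\to A$, a line bundle $P\in\Pic^0(A)$ and an integer $l>0$
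such that $M^{\otimes l}\simeq f^*P$.
\end{lem}

\begin{proof}
Set $k':=k^{1/q}$, and let $X'$ be the normalisation of $(X\times_kk')_{\mathrm{red}}$.
For $q\gg0$, the variety $X'$ is geometrically normal over $k'$, and its formation
commutes with increasing $q$ \cite[Remark 5.2]{Tan21}. On the normal projective variety
$X'\times_{k'}\overline k$, some power of any numerically trivial line bundle is pulled
back from $\Pic^0$ of the Albanese variety. Note that $\overline k=\bigcup_q k^{1/q}$.
Increasing $q$, we obtain a generating morphism $\alpha:X'\to A'$ over $k'$, a line
bundle $P\in\Pic^0(A')$ and $r>0$ with $M^{\otimes r}|_{X'}\simeq\alpha^*P$.

Since $K(X')^q\subset K(X)$ and $X$ is normal, $F^e:X\to X$ factors as
$X\xrightarrow{\theta}X'\to X$; compare the proof of \cite[Theorem 5.9]{Tan21}. The
surjective morphism $\theta$ lies over the field isomorphism $k'\to k$,
$c\mapsto c^q$. Regard $A'$ as an abelian variety $A$ over $k$ through this
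isomorphism. Then $f:=\alpha\circ\theta$ is generating, and
$f^*P\simeq M^{\otimes rq}$.
\end{proof}

\subsection{The filtration by weights}

\begin{thm}\label{t-semiample}
In Notation \ref{n-alb}, assume that $N\equiv D$ for a semi-ample $\Q$-Cartier
$\Q$-divisor $D$. Then $N\sim_{\Q}D$, and Theorem \ref{t-loc-triv} holds with $U_1=A$.
\end{thm}

\begin{proof}
By Lemma \ref{l-num-triv}, there are a generating morphism $f:X\to A$ and $l>0$ such
that
\begin{equation}\label{e-P}
lN=D'+f^*P.
\end{equation}
Here $lN$ is Cartier, $D'\sim lD$ is base point free, and $P$ is an algebraically
trivial divisor on $A$. Take $L$ and $E_n$ as in Theorem \ref{t-homog}.

We shall prove, for any such $f$ and $P$, that $P$ is torsion and that the weights of
$E_1$ differ by torsion elements. The first statement gives $N\sim_{\Q}D$. Then
\eqref{e-P} holds, after increasing $l$, with $f$ the Albanese morphism and $P=0$. So
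the second statement and Theorem \ref{t-loc-triv} complete the proof.

Let $\lambda:\Pic^0(\overline A)\to\Q$ be a group homomorphism. It suffices to show that
$\lambda(P)=0$ and that $\lambda$ is constant on the weights of $E_1$. Changing the sign
of $\lambda$, we may assume that $\lambda(P)\geq0$.

Apply Notation \ref{n-filt} to the generic fibre $Y$ of $f$. The decompositions
$E_n=\bigoplus E_n^Q$ give decompositions $R_n=\bigoplus R_n^Q$, which are compatible
with multiplication. For a nonzero $x=\sum x^Q\in R_n$, set
\[
\nu_n(x):=\min\{\lambda(Q)\mid x^Q\neq0\}.
\]
This is a filtration. Since $K(X)$ is a field, it even satisfies
\begin{equation}\label{e-additive}
\nu_{m+n}(xy)=\nu_m(x)+\nu_n(y).
\end{equation}

We claim that $\nu$ is $\gamma$-compatible for $\gamma:=\lambda(P)/l$. Write $q-1=ul+i$
with $0\leq i<l$. Then
\[
\lfloor(q-1)N\rfloor\leq ulN-iK_X\leq(1-q)K_X.
\]
Take $d$ so large that $\MO_Y(dL-iK_Y+jD')$ has no higher cohomology for all
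$0\leq i<l$ and $j\geq-\dim Y$. This is possible by Fujita vanishing. The Koszul complex
of $H^0(X,D')\otimes_k\MO_Y\to\MO_Y(D')$ shows, by induction on $u$, that
\[
V_{d,q}\subset H^0(Y,dL-iK_Y+uD')=H^0(X,uD')\,H^0(Y,dL-iK_Y).
\]
The last factor is the generic stalk of the homogeneous sheaf
$\mathcal H_i:=f_*\MO_X(dL-iK_X)$. By \eqref{e-P}, each $\sigma\in H^0(X,uD')$ defines
an $\MO_A$-linear map
\[
F^e_*\bigl(E_{qn-d}\otimes\mathcal H_i\otimes\MO_A(uP)\bigr)\to E_n,\qquad
x\otimes h\otimes a\mapsto\Tr^e(\sigma xha).
\]
Consider its component from the summand given by $E^{Q_1}_{qn-d}$ and
$\mathcal H_i^{Q_2}$ to $E_n^Q$. By Lemma \ref{l-slope}(2), this component vanishes
unless
\[
qQ=Q_1+Q_2+uP.
\]
For fixed $d$ there are only finitely many weights $Q_2$, and $|u-q/l|\leq1$. Applying
$\lambda$, we obtain $q\lambda(Q)\geq\lambda(Q_1)+q\gamma-C_d$ for a constant $C_d$.
This proves the claim.

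Proposition \ref{p-rigid}(1) now gives $\lambda(P)=0$. Take $G\leq dL$ as in
Proposition \ref{p-rigid}(2), and a nonzero $y\in H^0(G)$. For every nonzero $x\in R_1$
we have $xy\in H^0(G+L)$. By \eqref{e-additive},
\[
\nu_1(x)=\nu_{d+1}(xy)-\nu_d(y)=(d+1)b-db=b.
\]
Hence $\lambda$ takes the value $b$ on every weight of $E_1$.
\end{proof}

\subsection{Arbitrary base fields}\label{ss-fields}

\begin{proof}[Proof of Theorems \ref{intro-loc-triv} and \ref{intro-semiample}]
For Theorem \ref{intro-semiample}(1), we may replace $k$ by $H^0(X,\MO_X)$. So in all
cases $H^0(X,\MO_X)=k$.

There is a finitely generated subfield $k_0\subset k$ over which $X$, a log resolution,
and all the divisors involved are defined. By faithfully flat descent, the model
$(X_{k_0},\Delta_{k_0})$ is a klt pair with a log resolution, and it satisfies the same
positivity hypotheses. Let $k_1$ be a separable closure of $k_0$, chosen inside $k$ if
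$k$ is separably closed. The field $k_1$ is $F$-finite. By Remark \ref{r-bfr},
Theorems \ref{t-loc-triv} and \ref{t-semiample} apply over $k_1$.

Triviality of a line bundle on a proper scheme is unaffected by field extensions. So
$\Q$-linear equivalence descends from $k_1$ to $k_0$ and ascends to $k$. This proves
Theorem \ref{intro-semiample}(1). The remaining assertions follow by base change from
$k_1$ to $k$, since the Albanese morphism commutes with field extensions.
\end{proof}

\end{document}
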